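# Phase coherence time of a trapped Bose field at thermal equilibrium from the exact many-body dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The temporal coherence function of $N$ weakly interacting bosons in a harmonic trap is derived from the $N$-body Schrödinger equation. The gas is in the canonical ensemble and in the mean-field scaling, at any fixed fraction of the critical temperature. It is proved that the coherence function decays as a Gaussian, and the coherence time is obtained in closed form. This time grows as $\sqrt N$ and is inversely proportional to the coupling when the coupling is weak. The error bound is uniform as the interaction tends to zero, and no Bogoliubov, Markov or ergodic approximation is made. The decay remains Gaussian in narrow energy windows. The thermal time $\hbar/k_BT$ governs only a partial decay, which stops at the condensate fraction.

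## I. Introduction

A matter wave is coherent in time for as long as it can interfere with a delayed copy of itself. For a quantum field this property is measured by the correlation function $\langle\psi^\dagger(t)\psi(0)\rangle$, whose decay defines the coherence time. Below the critical temperature of a Bose gas, one mode holds a finite fraction of the atoms and dominates this function. At zero temperature its phase rotates at the chemical potential and coherence is not lost [1]. At finite temperature the condensate interacts with a thermal cloud, and its phase becomes uncertain even if the total atom number is fixed.

Schelle [2] estimated the coherence time of a nearly ideal trapped gas in the canonical ensemble by sampling the complex fugacities that solve the particle-number equation. The estimate is $300$–$450\ \mu$s for $N=1000$. It is bounded by the thermal time $\hbar\beta$ and stays finite when the scattering length vanishes. The correlation function itself is not calculated there.

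Other approaches describe the spreading of the condensate phase. Treating the thermal cloud as a Markovian reservoir gives phase diffusion [3]. Kuklov and Birman [4] found that thermal fluctuations of the chemical potential give ballistic spreading, and hence Gaussian decay. They evaluated the rate for non-interacting Bogoliubov quasiparticles. Sinatra, Castin and Witkowska [5, 6] included quasiparticle collisions through kinetic equations and quantum ergodicity. They obtained a different ballistic coefficient in the canonical ensemble, and diffusion at fixed energy. Castin and Sinatra [7] extended this theory to harmonic traps, to first order in the non-condensed fraction.

On the rigorous side, condensation of the trapped gas at temperatures comparable to the critical one is established [8], as is its Hartree dynamics on the mean-field time scale [9]. Equilibrium time correlations have been derived at fixed times in the classical-field limit, in one dimension [10] and recently in two and three [11]. These results do not reach times of order $\sqrt N$. To my knowledge, the thermal coherence time of a trapped condensate has not been derived from the many-body dynamics with a controlled error.

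Such a derivation is given below. The mechanism is the one proposed in Ref. [4]. The new result is a proof, with all interaction terms kept and for any non-condensed fraction, which also fixes the constant in the decay law. Since the Gibbs state is stationary, the long-time problem can be reduced to equilibrium estimates of two commutators. One gives a Josephson equation for the condensate phase. The other shows that the number of thermal atoms is almost conserved during the decay.

## II. Theory

Units with $\hbar=m=k_B=1$ are used, and $\beta=1/T$. For $n=N$ and $n=N-1$ bosons in $\mathbb R^3$ the Hamiltonian is

$$
H=\sum_{i=1}^n h_i+\frac{\lambda}{N}\sum_{i<j}v(x_i-x_j),\qquad h=-\tfrac12\Delta+\tfrac12\sum_{\alpha}\omega_\alpha^2x_\alpha^2 . \tag{1}
$$

The three trap frequencies are arbitrary positive numbers with geometric mean $\bar\omega$. The potential $v(x)=\int\hat v(p)e^{ipx}dp$ is a real Schwartz function with $\hat v\ge0$ and $\hat v(0)>0$. The coupling satisfies $0<\lambda\le\lambda_0$, where $\lambda_0$ is any fixed number, and it may tend to zero with $N$ at any rate. Averages $\langle\cdot\rangle$ refer to the $N$-particle Gibbs state $\rho=e^{-\beta H}/Z$ at

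$$
T=\theta T_c,\qquad T_c=\bar\omega\,[N/\zeta(3)]^{1/3},\qquad s=1-\theta^3, \tag{2}
$$

with fixed $0<\theta<1$. Thus $N$ is of order $T^3$. Constants in $\lesssim$ and $O(\cdot)$ are independent of $N$, $\lambda$ and time.

The field is split as $\psi=\phi\,a_0+\psi_\perp$. Here $\phi$ is the unique positive normalized minimizer of the Hartree functional $\langle\phi,h\phi\rangle+\frac{\lambda s}{2}\langle\phi^2,v*\phi^2\rangle$. It satisfies

$$
k\phi=0,\qquad k=h+\lambda s\,v*\phi^2-\mu\ge 0 . \tag{3}
$$

Let $q=1-|\phi\rangle\langle\phi|$. The operator $k$ is an oscillator plus a potential that is bounded together with all its derivatives. Hence $\phi$ is a Schwartz function, $k$ has a gap above zero, and $k^{-1}q$ preserves Schwartz space. By continuity, these properties are uniform on $0\le\lambda\le\lambda_0$.

The response of the chemical potential to the condensate fraction is

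$$
\kappa=\min_{u\perp\phi,\ u\ \mathrm{real}}\Big\{\lambda\big\langle\phi^2+2u\phi,\;v*(\phi^2+2u\phi)\big\rangle+\frac2s\langle u,ku\rangle\Big\}. \tag{4}
$$

The minimizer obeys

$$
ku=-\lambda s\,qw\phi,\qquad w=v*(\phi^2+2u\phi),\qquad \kappa=\lambda\langle\phi,w\phi\rangle . \tag{5}
$$

This is the derivative of Eq. (3) with respect to $s$, so $u=s\,\partial_s\phi$ and $\kappa=\partial_s\mu$. By Eq. (5), all Schwartz seminorms of $u$ are $O(\lambda)$. The trial function $u=0$ gives $\kappa\lesssim\lambda$. Also $\kappa\gtrsim\lambda$, because $\hat v(0)>0$ and $\phi^2+2u\phi$ has integral one and bounded first moment.

The coherence time will be

$$
\boxed{\ \tau=\frac{N}{\kappa\,\sigma_N}=\sqrt{\frac{\zeta(3)}{\zeta(2)}}\Big(\frac{T_c}{T}\Big)^{3/2}\frac{\sqrt N}{\kappa}\ },\qquad \sigma_N^2=\zeta(2)\frac{T^3}{\bar\omega^3}. \tag{6}
$$

Here $\sigma_N^2$ is Politzer's variance of the ideal condensate number [12]. Further, set

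$$
\sigma_E^2=\frac{12\zeta(4)T^5}{\bar\omega^3},\qquad r^2=\frac{3\zeta(3)^2}{4\zeta(2)\zeta(4)}\approx0.609,\qquad r>0 .
$$

Write $a(f)=\int\bar f\psi$ and $B(t)=e^{itH}Be^{-itH}$.

**Theorem.** *There are real numbers $\Omega=\mu+O(\lambda/T)$ and $E_N$ with the following properties.*

*(a) For all normalized $f,g\in L^2(\mathbb R^3)$ and all $t$,*

$$
\Big|\frac{\langle a^\dagger(f)(t)\,a(g)\rangle}{N}-s\,\langle\phi,f\rangle\langle g,\phi\rangle\,e^{i\Omega t-t^2/2\tau^2}\Big|\lesssim N^{-1/18}\Big(1+\frac{t^2}{\tau^2}\Big). \tag{7}
$$

*(b) Let $\langle\cdot\rangle_\delta$ be the Gibbs state conditioned on $|H-E_N|\le\delta\sigma_E$. For fixed $\delta>0$ and fixed $x=t/\tau$,*

$$
\lim_{N\to\infty}e^{-i\Omega t}\,\frac{\langle a_0^\dagger(t)a_0\rangle_\delta}{sN}=e^{-(1-r^2)x^2/2}\;\frac{\int_{-\delta}^{\delta}\cos(rxy)\,e^{-y^2/2}dy}{\int_{-\delta}^{\delta}e^{-y^2/2}dy}. \tag{8}
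$$

The proof compares $\rho$ with an ideal gas of excitations. As in Ref. [13], the $N$-particle space is identified with the subspace $N_+\le N$ of the Fock space $\mathcal F$ over $qL^2$. Here $N_+=d\Gamma(q)$, and $d\Gamma$ denotes second quantization. Let $\Pi$ project onto this subspace.

On $\mathcal F$, let $\rho_0=e^{-\beta d\Gamma(k)}/Z_0$. Its one-body density matrix is $\gamma=q/(e^{\beta k}-1)$. Denote the positive eigenvalues of $k$ by $\epsilon_j$ and the corresponding eigenvalues of $\gamma$ by $\gamma_j$. By min–max, the number of $\epsilon_j\le\epsilon$ is $\epsilon^3/6\bar\omega^3+O(\epsilon^2+1)$. The Feynman–Kac formula and the gap give $(qe^{-tk})(x,x)\lesssim t^{-3/2}$. With $\nu=(1-s)N-\operatorname{Tr}\gamma$, it follows that

$$
\|\gamma\|\lesssim T,\quad \operatorname{Tr}\gamma^2\lesssim N,\quad |\nu|\lesssim T^2,\quad \gamma(x,x)\lesssim T^{3/2},\quad (k+K)^{-2}(x,x)\lesssim K^{-1/2} \tag{9}
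$$

for $K\ge1$.

For a self-adjoint one-body operator $b$, write $\bar b=\langle\phi,b\phi\rangle$. Define

$$
F(b)=d\Gamma(b)-sN\bar b,\qquad Y(qbq)=d\Gamma(qbq)-\operatorname{Tr}\gamma b,\qquad \ell(f)=a_0^\dagger a(f)+a^\dagger(f)a_0 ,
$$

where $f\perp\phi$. Particle-number conservation gives $a_0^\dagger a_0=sN+\nu-Y(q)$. Therefore, for $N$ particles,

$$
S(b):=F(b)-\operatorname{Tr}\gamma b=\nu\bar b+Y\big(q(b-\bar b)q\big)+\ell(qb\phi). \tag{10}
$$

Completing the square in the interaction brings Eq. (1) to the form

$$
H=d\Gamma(k)+W+S(V_T),\qquad W=\frac{\lambda}{2N}\int\hat v(p)\big[S(\cos px)^2+S(\sin px)^2\big]dp\ \ge0 . \tag{11}
$$

Here $V_T=\frac{\lambda}{N}\int v(\cdot-y)\gamma(y,y)\,dy$ is the mean field of the thermal cloud. By Eq. (9), $\|V_T\|_{C^m}\lesssim\lambda T^{-3/2}$ for every $m$. A constant and the term $n[\mu-\lambda v(0)/2N]$ have been dropped, since they only shift $E_N$ and $\Omega$.

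In the excitation picture, $a_0^\dagger a(f)$ becomes $\sqrt{N_0}\,a(f)$ with $N_0=\max(N-N_+,0)$. Equations (10) and (11) then define $S$ and $W$ on all of $\mathcal F$, where both commute with $\Pi$.

## III. Quantitative analysis

Write $\|B\|_\rho=\|B\rho^{1/2}\|_{\rm HS}$, and similarly for other states. For self-adjoint $B$, write $\|B\|_4=\langle B^4\rangle^{1/4}$. The letter $V$ denotes a real multiplication operator. It suffices to consider large $N$. Steps 1–3 concern the equilibrium state, Steps 4 and 5 bound the two commutators, and Steps 6 and 7 prove the theorem.

**Step 1: exponential moments.** Let $b$ be bounded and self-adjoint, and let it preserve the domain of $k$. Suppose that

$$
d(b)=\|b\|^2+\|[b,[b,k]]\|<\infty .
$$

If $\|b\|\le1$ and $B=d\Gamma(b)$, then

$$
\operatorname{Tr}e^{B}e^{-\beta H}\le e^{C\beta Nd(b)}\operatorname{Tr}e^{B-\beta H}. \tag{12}
$$

This inequality plays the role of the double-commutator correlation inequalities of Refs. [14, 15]. Its proof uses a Combes–Thomas conjugation [16] and singular-value majorization [17].

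By Eq. (1), $[B,[B,H]]$ consists of $N$ one-body terms of norm $O(d(b))$ and $O(N^2)$ two-body terms of norm $O(\|b\|^2/N)$. Conjugation with $e^{yB}$ acts on at most two particles in each term. Taylor's formula thus gives, for $0\le y\le1$,

$$
\tfrac12\big(e^{yB}He^{-yB}+e^{-yB}He^{yB}\big)\ge H-CNd(b).
$$

The operator $U(y)=e^{yB}e^{-y\beta H}$ solves $U'=(B-\beta e^{yB}He^{-yB})U$. The Hermitian part of the generator is at most $B-\beta H+C\beta Nd(b)$. Let $g_1\ge g_2\ge\dots$ be the eigenvalues of this upper bound.

Let $\Psi$ be a finite combination of $m$-fold exterior products of eigenvectors of $H$. Since $e^{yB}$ preserves the domain of $H$,

$$
\partial_y\|\wedge^mU(y)\Psi\|^2\le2(g_1+\dots+g_m)\|\wedge^mU(y)\Psi\|^2 .
$$

Hence the product of the $m$ largest singular values of $U(1)$ is at most $e^{g_1+\dots+g_m}$, for every $m$. Such product inequalities imply the corresponding inequalities for sums [17]. This proves Eq. (12).

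**Step 2: fluctuations in the interacting state.** Wick's rule and Eqs. (9) and (10) give $\|S(V)\|_{\rho_0}\lesssim T^2\|V\|_\infty$, so $\operatorname{Tr}\rho_0W\lesssim T$. Chebyshev's inequality gives $\operatorname{Tr}\rho_0\Pi=1-O(1/N)$. Using the normalized state $\Pi\rho_0\Pi$ in the Gibbs variational principle yields

$$
Z\gtrsim Z_0 . \tag{13}
$$

For an upper bound, put $f=qV_T\phi$ and use $-\ell(f)\le T+(N/T)a^\dagger(f)a(f)$. Equation (10) then gives $-\beta S(V_T)\le C+Y(b_0)$, where

$$
b_0=-\beta q(V_T-\bar V_T)q+\beta^2N|f\rangle\langle f|,\qquad \|b_0\|\lesssim T^{-2}.
$$

For $b=qbq$, define the seminorm $\sigma_0(b)^2=\operatorname{Tr}\gamma b^2+\operatorname{Tr}(\gamma b)^2$. By Eq. (9), $\sigma_0(b)^2\lesssim N\|b\|^2$. If $\|b\|\le c/T$ with $c$ small, then

$$
\operatorname{Tr}\rho_0e^{Y(b)}=\frac{e^{-\operatorname{Tr}\gamma b}}{\det[1-\gamma^{1/2}(e^b-1)\gamma^{1/2}]}\le e^{C\sigma_0(b)^2},
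$$

because $-\ln(1-z)\le z+z^2$ for $|z|\le\frac12$. Now drop $W\ge0$, extend the trace to $\mathcal F$, and apply the Golden–Thompson inequality. With Eq. (13),

$$
Z^{-1}\operatorname{Tr}e^{Y(b)-\beta H}\lesssim\operatorname{Tr}\rho_0e^{Y(b+b_0)}\lesssim e^{C\sigma_0(b)^2}. \tag{14}
$$

By the Peierls–Bogoliubov inequality, the left side is at least $e^{\langle Y(b)\rangle}$. For $b$ of rank one this shows

$$
\langle a^\dagger(f)a(f)\rangle\lesssim T\|f\|^2\qquad(f\perp\phi). \tag{15}
$$

Next put $\sigma(b)^2=\sigma_0(b)^2+T^2d(b)$, and apply Eqs. (12) and (14) to $\pm cb/\sigma(b)$. Since $\beta N\lesssim T^2$, one obtains $\langle e^{\pm cY(b)/\sigma(b)}\rangle\lesssim1$. Hence

$$
\|Y(b)\|_4\lesssim\sigma(b). \tag{16}
$$

Equation (16) is needed in four cases.

(i) For a bounded real function $g$ with $g(0)=0$,

$$
\|Y(g(k))\|_4^2\lesssim\sum_j\gamma_j(1+\gamma_j)g(\epsilon_j)^2+T^2\|g\|_\infty^2,\qquad \gamma_j(1+\gamma_j)\le\frac{T^2}{\epsilon_j^2}. \tag{17}
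$$

(ii) For $b=qVq$, the double commutator is $-q|\nabla V|^2q$ plus rank-one terms built from $V\phi$ and $[k,V]\phi$. So $d(b)\lesssim\|V\|_{C^2}^2$. For the Schwartz function $w$, Eq. (9) also gives $\operatorname{Tr}\gamma w^2\lesssim T^{3/2}$ and $\operatorname{Tr}(\gamma w)^2\lesssim T^2\|w(k+1)^{-1}\|_{\rm HS}^2\lesssim T^2$. Therefore

$$
\|Y(qVq)\|_4\lesssim\sqrt N\,\|V\|_{C^2},\qquad \|Y(qwq)\|_4\lesssim T . \tag{18}
$$

(iii) For $b=|f\rangle\langle f|$, one gets $\|a^\dagger(f)a(f)\|_4\lesssim T\|kf\|^2$. As $\|a_0\|\le\sqrt N$, it follows that $\|\ell(f)\|_4\lesssim T^2\|kf\|$.

(iv) Let $b$ be multiplication by a Schwartz function, or a finite sum of operators $|f\rangle\langle g|$ with Schwartz $f,g$. Then $|\operatorname{Tr}\gamma b|\lesssim\sqrt N$ and $\sigma(qbq)\lesssim\sqrt N$. Equation (10) and the previous cases give

$$
\|F(b)\|_4\lesssim T^2,\qquad \|S(V)\|_4\lesssim T^2\|V\|_{C^2}. \tag{19}
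$$

The first constant is controlled by finitely many seminorms of the functions in $b$.

Products of two such observables are handled as follows. Let $B_i$ equal $d\Gamma(b_i)$ plus a real constant, and let $\alpha_i=\|B_i\|_4+\|b_i\|$. With $D=[B_2,B_1]$,

$$
\langle B_2B_1^2B_2\rangle=\langle B_1^2B_2^2\rangle+\big\langle(2B_1D+[D,B_1])B_2\big\rangle .
$$

Both commutators are one-body operators, so $\|D\|\le2N\|b_1\|\|b_2\|$ and $\|[D,B_1]\|\le4N\|b_1\|^2\|b_2\|$. The Cauchy–Schwarz inequality gives

$$
\|B_1B_2\|_\rho\le\alpha_1\alpha_2+2N\|b_1\|\|b_2\| . \tag{20}
$$

**Step 3: the thermal cloud is asymptotically ideal.** Let $P$ project onto the modes with $0<\epsilon_j\le T^{1/4}$, and let $P'=q-P$. The space $\mathcal F$ factorizes into low and high modes. The claim is that the high-mode marginals satisfy

$$
\operatorname{Tr}\big|\rho^{\rm high}-\rho_0^{\rm high}\big|\lesssim T^{-1/4}. \tag{21}
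$$

Consider the trial state $\tilde\rho=\rho^{\rm low}\otimes\rho_0^{\rm high}$. On $\mathcal F$, the Hamiltonian $d\Gamma(k)+\Pi(W+S(V_T))\Pi$ has partition function $Z+O(Z_0/N)$, which is $Z(1+O(1/N))$ by Eq. (13). Since $\rho_0$ is a product state, the relative entropy $\mathcal D$ obeys

$$
\mathcal D(\rho\|\rho_0)\ge\mathcal D(\tilde\rho\|\rho_0)+\mathcal D(\rho^{\rm high}\|\rho_0^{\rm high}).
$$

The variational principle and $\Pi W\Pi\le W$ then give

$$
\mathcal D(\rho^{\rm high}\|\rho_0^{\rm high})\le\beta\operatorname{Tr}(\tilde\rho-\rho)W+\beta\|S(V_T)\|_{\tilde\rho}+\beta\|S(V_T)\|_\rho+C/N . \tag{22}
$$

For a given $V$, put $f=qV\phi$ and $L=\nu\bar V+\sqrt{sN}\,[a(Pf)+a^\dagger(Pf)]$. This operator acts only on low modes. By Eq. (15), $\|L\|_{\tilde\rho}=\|L\|_\rho\lesssim T^2\|V\|_\infty$. In both states,

$$
\|S(V)-L\|_{\rho},\ \|S(V)-L\|_{\tilde\rho}\lesssim\sqrt N\,\|V\|_{C^4}. \tag{23}
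$$

To check this, take $\|V\|_{C^4}=1$. Since $\operatorname{Tr}\gamma P\lesssim T^{3/2}$, Eq. (17) shows that $d\Gamma(P)$ and $Y(q)$ have fourth-moment norms $O(\sqrt N)$ in both states. The difference $S(V)-L$ has three parts.

- The term $\ell(P'f)$ has norm $O(\sqrt{NT}\,\|P'f\|)$, and $\|P'f\|\le T^{-1/2}\|k^2f\|$.
- The error from replacing $\sqrt{N_0}$ by $\sqrt{sN}$ in $\ell(Pf)$ is controlled by $|\sqrt{N_0}-\sqrt{sN}|\le|\nu-Y(q)|/\sqrt{sN}$. Since $Y(q)$ and $d\Gamma(P)$ commute, its squared norm is $O(N^{-1}T^4\sqrt N)=O(T^{5/2})$.
- The term $Y(q(V-\bar V)q)$ is covered in $\rho$ by Eq. (18). In $\tilde\rho$, its low–low block is bounded by $2d\Gamma(P)+2\operatorname{Tr}\gamma P$, and its high–high block has variance $O(N)$. By Wick's rule for the high modes, the mixed blocks have squared norm $\lesssim(1+\|\gamma\|)(\langle d\Gamma(P)\rangle+\operatorname{Tr}P)\lesssim T^{5/2}$.

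This proves Eq. (23). Hence $|\operatorname{Tr}(\tilde\rho-\rho)S(V)^2|\lesssim T^2\sqrt N\|V\|_{C^4}^2$. After integration against $\hat v$, the right side of Eq. (22) is $O(T^{-1/2})$. Pinsker's inequality gives Eq. (21).

**Step 4: the Josephson equation.** The frequency of $a_0$ has fluctuations of order $\lambda N^{-1/3}$ caused by collective oscillations. These are larger than the line width $1/\tau$. They are removed by dressing $a_0$ with the phase mode known from Bogoliubov theory [18]. Define

$$
A=a_0\Big(1+\frac{J}{sN}\Big),\qquad J=d\Gamma(j),\qquad j=|\phi\rangle\langle u|-|u\rangle\langle\phi| .
$$

Then $\|A\|\lesssim\sqrt N$. Since $iJ=F(ij)$, Eq. (19) gives $\|A-a_0\|_\rho\lesssim T^{1/2}$.

The fluctuating part of the chemical potential is represented by

$$
X=-\frac{\kappa}{N}Y(\chi),\qquad \chi=\Big(\frac{k}{k+K}\Big)^2,\qquad K=T^{2/3}.
$$

With $\Omega'=(\kappa\nu+\lambda\operatorname{Tr}\gamma w)/N=O(\lambda/T)$, the claim is

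$$
\mathcal R:=[A,H]-A(\Omega'+X),\qquad \|\mathcal R\|_\rho\lesssim\lambda T^{-1/6}. \tag{24}
$$

Expand $v(x-y)=\sum_iV_i(x)e_i(y)$, where the $e_i$ are the real Hermite functions and $V_i=v*e_i$. For Schwartz $f$, the function $f(x)v(x-y)$ is Schwartz on $\mathbb R^6$. All seminorms of $V_i\phi$ and $V_iu/\lambda$ therefore decay faster than any power of $i$, while those of $e_i$ grow polynomially. This makes every sum over $i$ below absolutely convergent.

Up to a constant, $H$ equals $d\Gamma(k)$ plus the operator $W$ with $S$ replaced by $F$. The commutation relations give the exact identities

$$
[a_0,H]=\frac\lambda N\Big[a_0F(v*\phi^2)+\sum_ia(qV_i\phi)F(e_i)-\frac{v(0)}2a_0\Big],
$$

$$
[J,H]=\ell(ku)+2\lambda s\,F\big(v*(u\phi)\big)+\frac{\lambda}{2N}\sum_i\big\{F(e_i),F([j,V_i])\big\}.
$$

The second uses $\langle\phi,[j,V_i]\phi\rangle=2\langle\phi,V_iu\rangle$.

By Eqs. (19) and (20), a product of two operators $F$ has $\rho$-norm $O(T^4)$. For Schwartz $f\perp\phi$, case (iii) and Eq. (20) give

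$$
\|a(f)F\|_\rho^2\le\|F\|_\rho\,\|a^\dagger(f)a(f)F\|_\rho\lesssim T^5 .
$$

Insert both identities into $[A,H]=[a_0,H](1+J/sN)+a_0[J,H]/sN$. The remainder terms have the forms $\lambda N^{-1}a(f)F$, $\lambda N^{-2}a(g)FF$ and $\lambda N^{-1}a_0$. Using $\|a(g)\|\le\sqrt N\|g\|$, each is $O(\lambda T^{-1/2})$. Thus, in $\rho$-norm,

$$
[A,H]=\frac{a_0}{N}\Big[\lambda F(w)+\frac1s\ell(ku)\Big]+O(\lambda T^{-1/2}).
$$

Now expand $F(w)$ by Eq. (10). The two $\ell$ terms cancel by Eq. (5), which leaves

$$
[A,H]=a_0\Big[\Omega'+X-\frac\kappa NY(q-\chi)+\frac\lambda NY(qwq)\Big]+O(\lambda T^{-1/2}).
$$

Since $0\le q-\chi\le2K/(k+K)$, Eq. (17) gives

$$
\|Y(q-\chi)\|_\rho\lesssim T\sqrt K=\sqrt N\,O(T^{-1/6}). \tag{25}
$$

This term contributes $O(\lambda T^{-1/6})$. The term with $Y(qwq)$ contributes $O(\lambda T^{-1/2})$ by Eq. (18). Finally, $\|(A-a_0)(\Omega'+X)\|_\rho\lesssim\lambda T^{-1/2}$ by Eqs. (17), (19) and (20). This proves Eq. (24).

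**Step 5: near conservation of the thermal atom number.** The claim is

$$
\|[H,d\Gamma(\chi)]\|_\rho\lesssim\lambda T^{-1/6}. \tag{26}
$$

Put $b=i[V,\chi]$ and $I(V)=d\Gamma(b)$. Since $\chi\phi=0$ and $\chi$ commutes with $\gamma$, one has $\bar b=\operatorname{Tr}\gamma b=0$. Hence

$$
I(V)=Y(qbq)+\ell(-i\chi V\phi).
$$

By case (iii), the last term has fourth-moment norm $\lesssim T^2K^{-2}\|k^3V\phi\|\lesssim T^{2/3}\|V\|_{C^6}$.

For the first term, let $G=K/(k+K)$, so that $\chi=(1-G)^2$. Then

$$
[V,\chi]=-\{1-G,[V,G]\},\qquad [V,G]=K^{-1}G[k,V]G,\qquad [k,V]=-\tfrac12\sum_\alpha\{\partial_\alpha,\partial_\alpha V\}.
$$

The form bound $-\Delta+x^2\lesssim k+K$ gives $\|\partial_\alpha G\|+\|x_\alpha G\|\lesssim K^{1/2}$. The operator $[k,[k,V]]$ is of second order with bounded coefficients, apart from a multiplication operator of size $O(|x|)$. Therefore

$$
\|b\|\lesssim K^{-1/2}\|V\|_{C^1},\qquad \|[k,b]\|\lesssim\|V\|_{C^4},\qquad d(qbq)\lesssim K^{-1/2}\|V\|_{C^4}^2 .
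$$

For general $V$ it follows that $\sigma(qbq)^2\lesssim(N/K+T^2K^{-1/2})\|V\|_{C^4}^2$.

For Schwartz $V$ a better bound holds. Equation (9) gives $\|(\partial_\alpha V)G\|_{\rm HS}\lesssim K^{3/4}$, so $\|[V,G]\|_{\rm HS}\lesssim K^{1/4}$. Moreover $\|\gamma^{1/2}(1-G)\|^2\le T/K$. Hence $\operatorname{Tr}\gamma b^2\lesssim TK^{1/2}$ and $\operatorname{Tr}(\gamma b)^2\lesssim T^2K^{-1/2}$. By Eq. (16),

$$
\|I(V)\|_4\lesssim T^{7/6}\|V\|_{C^6}\ \text{ in general},\qquad \|I(V)\|_4\lesssim T^{5/6}\ \text{ for Schwartz }V, \tag{27}
$$

where the second constant is controlled by a seminorm of $V$.

Now commute $d\Gamma(\chi)$ with Eq. (11), and split $S(V)=Y(qVq)+F(V-qVq)$. The finite-rank operator $V-qVq$ depends only on $V\phi$, so the Hermite expansion applies to that part. The result is

$$
\begin{aligned}
i[H,d\Gamma(\chi)]={}&I(V_T)+\frac{\lambda}{2N}\int\hat v(p)\sum_{V=\cos px,\ \sin px}\{Y(qVq),I(V)\}\,dp\\
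&+\frac{\lambda}{2N}\sum_i\{F(V_i-qV_iq),I(e_i)\}.
\end{aligned}
$$

By Eqs. (18)–(20) and (27), the three terms have $\rho$-norms of order at most

$$
\lambda T^{-3/2}T^{7/6},\qquad \frac\lambda N\big(T^{3/2}T^{7/6}+NK^{-1/2}\big),\qquad \frac\lambda N\big(T^2T^{5/6}+NK^{-1/2}\big).
$$

The first two are $O(\lambda T^{-1/3})$ and the last is $O(\lambda T^{-1/6})$. This proves Eq. (26).

**Step 6: proof of part (a).** The definition of $\mathcal R$ gives

$$
\frac{d}{dt}\Big[A(t)\rho^{1/2}e^{it(\Omega'+X)}\Big]=-i\Big[\mathcal R(t)\rho^{1/2}+A(t)\big(X(t)\rho^{1/2}-\rho^{1/2}X\big)\Big]e^{it(\Omega'+X)} .
$$

Because $\rho$ is stationary, $\|\mathcal R(t)\|_\rho=\|\mathcal R\|_\rho$ and $\|X(t)-X\|_\rho\le|t|\,\|[H,X]\|_\rho$. The eigenvalues $p_m\propto e^{-\beta E_m}$ of $\rho$ obey

$$
|\sqrt{p_m}-\sqrt{p_n}|\le\tfrac\beta2|E_m-E_n|\max(\sqrt{p_m},\sqrt{p_n}),
$$

so $\|[X,\rho^{1/2}]\|_{\rm HS}\le\beta\|[H,X]\|_\rho$.

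By Eqs. (24) and (26), the derivative therefore has Hilbert–Schmidt norm

$$
\lesssim T^{-1/6}\big[\lambda+\lambda^2(|t|+\beta)/\sqrt N\big].
$$

Put $x=t/\tau$ and recall that $\tau$ is of order $\sqrt N/\lambda$. Integrating in time and replacing $A$ by $a_0$ gives

$$
\big\|a_0(t)\rho^{1/2}-a_0\rho^{1/2}e^{-it(\Omega'+X)}\big\|_{\rm HS}\lesssim\sqrt N\,T^{-1/6}(1+x^2). \tag{28}
$$

Let $\Phi$ be a function of $H$ with $|\Phi|\le1$. Take the scalar product with $a_0\rho^{1/2}\Phi$, and use $\|a_0^\dagger a_0-sN\|_\rho\lesssim T^2$. This yields

$$
N^{-1}\langle\Phi\,a_0^\dagger(t)a_0\rangle=s\,e^{i\Omega't}\operatorname{Tr}\big(e^{itX}\Phi\rho\big)+O\big(T^{-1/6}(1+x^2)\big). \tag{29}
$$

Set $\Phi=1$. The operators $Y(\chi)$ and $Y(P')$ commute, and by Eqs. (17) and (25) they differ by $O(\sqrt N\,T^{-1/6})$ in $\rho$-norm. Together with Eq. (21),

$$
\langle e^{itX}\rangle=\operatorname{Tr}\rho_0\,e^{-ixY(P')/\sigma_N}+O\big(T^{-1/6}(1+|x|)\big).
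$$

In $\rho_0$, $Y(P')$ is a sum of independent centered geometric variables. By the eigenvalue count, its variance is $\sigma_N^2(1+O(T^{-3/4}))$. The third absolute moments sum to $O(\sum_j(\gamma_j+\gamma_j^3))=O(T^3\ln T)$. Lyapunov's estimate shows that the characteristic function equals

$$
e^{-x^2/2}+O\big(T^{-3/4}+|x|^3T^{-3/2}\ln T\big).
$$

This error is admissible for $|x|\le T^{1/12}$. For larger $|x|$, Eq. (7) is trivial because its left side is bounded.

Restoring the term dropped in Eq. (11) gives $\Omega=\Omega'+\mu-\lambda v(0)/2N$ and proves Eq. (7) for $f=g=\phi$. In general, $a(g)=\langle g,\phi\rangle a_0+a(qg)$. By Eq. (15), the additional terms contribute $O(\sqrt{NT}/N)=O(1/T)$. This proves part (a).

**Step 7: proof of part (b).** With $H$ normalized as in Eq. (11), take $E_N=\operatorname{Tr}\gamma k$. Put $\eta=(H-E_N)/\sigma_E$ and $\eta'=Y(kP')/\sigma_E$. Then

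$$
\sigma_E(\eta-\eta')=Y(kP)+W+S(V_T).
$$

By Eqs. (17) and (19) this has $\rho$-norm $o(T^{5/2})$. Since $\eta$ commutes with $\rho$, Duhamel's formula gives $\|e^{iy\eta}-e^{iy\eta'}\|_\rho\le|y|\,\|\eta-\eta'\|_\rho\to0$.

In $\rho_0$, the variance of $Y(kP')$ is asymptotic to $\sigma_E^2$. Its covariance with $Y(P')$ is asymptotic to $3\zeta(3)T^4/\bar\omega^3=r\sigma_N\sigma_E$. Equation (21) and the two-dimensional Lyapunov theorem give, as in Step 6,

$$
\operatorname{Tr}\big(e^{itX}e^{iy\eta}\rho\big)\to e^{-(x^2-2rxy+y^2)/2}.
$$

By Fourier integration, for every Schwartz function $\Phi$,

$$
\operatorname{Tr}\big(e^{itX}\Phi(\eta)\rho\big)\to e^{-(1-r^2)x^2/2}\int\Phi(z)\,e^{-irxz-z^2/2}\frac{dz}{\sqrt{2\pi}} .
$$

The case $x=0$ shows that $\eta$ converges in law to a standard Gaussian. Changing $\Phi$ to $\Phi'$ changes the trace by at most $\langle|\Phi-\Phi'|(\eta)\rangle$. The limit therefore extends to the indicator function of $[-\delta,\delta]$. Inserting it in Eq. (29) and normalizing proves Eq. (8). $\square$

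## IV. Discussion

For a very weakly interacting gas, Eq. (5) gives $\kappa=\lambda\langle\phi_0^2,v*\phi_0^2\rangle(1+O(\lambda))$, with $\phi_0$ the oscillator ground state. Suppose also that the range of $v$ is small compared with the oscillator lengths. Then $\kappa\approx\sqrt{2/\pi}\,\hbar\bar\omega Na/a_{\rm ho}$, where $a$ is the Born scattering length and $a_{\rm ho}=\sqrt{\hbar/m\bar\omega}$. Equation (6) becomes

$$
\tau\approx\sqrt{\frac3\pi}\;\frac{a_{\rm ho}}{a\,\bar\omega}\Big(\frac{\hbar\bar\omega}{k_BT}\Big)^{3/2}. \tag{30}
$$

For the trap of Ref. [2], with frequencies $2\pi\times(42,42,120)$ Hz and $T=10$ nK, this is $0.40\ \text{ms}\times a_{\rm ho}/a$. For $a/a_{\rm ho}=10^{-4}$ it is about 4 s. This is an evaluation of the asymptotic formula, and the error bound does not certify its accuracy at $N=1000$.

The thermal time appears in the correlation function summed over all modes. For each particle, the $N$-body Hamiltonian differs by a bounded operator of norm $O(1)$ from the sum of its $k$ and the Hamiltonian of the other $N-1$ particles. Duhamel's formula thus gives

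$$
N^{-1}\int\langle\psi^\dagger(x,t)\psi(x,0)\rangle\,dx=N^{-1}\langle d\Gamma(e^{itk})\rangle+O(|t|).
$$

At $t=y\hbar\beta$, Eq. (17) and the eigenvalue count show that this converges to

$$
s+\frac{1-s}{\zeta(3)}\sum_{l\ge1}\frac1{(l-iy)^3}, \tag{31}
$$

as in the ideal gas (compare Ref. [19]). The sub-millisecond scale of Ref. [2] is thus comparable to the dephasing time of the thermal cloud. The condensate keeps its phase for the much longer time $\tau$, with $\tau/\hbar\beta$ of order $N^{5/6}/\lambda$.

The theorem also decides which ballistic coefficient applies in this regime. Ergodic theory retains only the part of the number fluctuation that is correlated with the energy. For $k_BT\gg\mu$ it leads to the factor $3\zeta(3)/4\zeta(4)$ in $1/\tau^2$ (Eq. (38) of Ref. [7]). Equation (6) has $\zeta(2)/\zeta(3)$ in its place, which is larger by $1/r^2\approx1.64$.

Likewise, letting $\delta\to0$ in Eq. (8) leaves a Gaussian with coherence time $\tau/\sqrt{1-r^2}\approx1.60\,\tau$. Its rate corresponds to the microcanonical ideal-gas variance of Navez *et al.* [20]. These results do not contradict Refs. [5–7], which concern times longer than the collision time. Equation (26) shows that in the mean-field scaling the phase is lost before collisions change the thermal atom number appreciably.

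The proof requires a fixed smooth potential of positive type. It does not cover the Gross–Pitaevskii or Thomas–Fermi limits. The exponent $1/18$ is not claimed to be optimal, and Eq. (7) is informative for $|t|\ll N^{1/36}\tau$. Some restriction on time is necessary, because the spectrum is discrete and the correlation function is almost periodic.

## V. Conclusion

The equilibrium coherence function of a harmonically trapped mean-field Bose gas has been derived from the exact dynamics through its entire initial decay, at any fixed fraction of the critical temperature. The decay is Gaussian, with the coherence time of Eq. (6). Its cause is the thermal fluctuation of the condensate number, which shifts the chemical potential and stays frozen while the phase spreads. The coherence time is finite for every positive coupling and diverges in the ideal-gas limit. Extending the two commutator estimates to contact interactions, and to the regime where collisions compete with dephasing, remains open.
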